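\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\dalb}{\delta_{\rm alb}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\title[The canonical degree of arbitrary curves]{A uniform bound on the canonical degree of arbitrary curves on surfaces of irregularity at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be an irreducible curve of geometric genus $g\ge1$ on a minimal complex surface $S$ of general type with irregularity $q\ge 2$. We prove that $K_SC\le \bigl(4+c\,\frac{g-1}{q-1}\bigr)K_S^2$ for an explicit absolute constant $c$. This extends to all curves the bound, linear in $K_S^2$, found by Mendes Lopes and Pardini for Albanese defective curves. The number $4$ and the order of growth of the second term are optimal. For Albanese defect $1$ we show that their bound is attained, and for defect $\ge2$ we improve it by a term of the optimal order $\sqrt{K_S^2}$.
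\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a minimal surface of general type of irregularity $q\ge2$, with Albanese map $a\colon S\to A:=\Alb(S)$, and let $C\subset S$ be an irreducible curve of geometric genus $g$. The {\em Albanese defect} $\dalb(C)$ is the codimension of the smallest translate of an abelian subvariety of $A$ that contains $a(C)$. Generalizing a result of Lu \cite{lu} on curves of genus $\le 1$, Mendes Lopes and Pardini \cite[Theorem 1.1]{mlp} proved that
\begin{align}
K_SC&\le K_S^2-\dalb(C) &&\text{if } \dalb(C)\ge2,\label{eq:mlp2}\\
K_SC&\le 4K_S^2+2g-2 &&\text{if } \dalb(C)=1.\label{eq:mlp1}
\end{align}
A curve with positive defect has $C^2\le0$, so most curves are not covered by these inequalities. Our main result treats all the remaining ones.

\begin{thm}\label{main}
Let $S$ be a minimal surface of general type with $q\ge2$ and let $C\subset S$ be an irreducible curve of geometric genus $g$ with $\dalb(C)=0$. Then:
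\begin{enumerate}
\item if the Albanese map is not surjective (for instance if $q\ge3$), then $$K_SC\le 32\,\frac{g-1}{q-1}\,K_S^2;$$
\item if the Albanese map is surjective (so that $q=2$), then $$K_SC\le 5000\,(g-1)K_S^2.$$
\end{enumerate}
\end{thm}

The second result concerns the sharpness of \eqref{eq:mlp2} and \eqref{eq:mlp1}.

\begin{thm}\label{defective}
For irreducible curves $C$ on minimal surfaces $S$ of general type with $q\ge2$ the following hold:
\begin{enumerate}
\item if $\dalb(C)\ge2$, then $K_SC\le K_S^2-2\sqrt{K_S^2}+2$;
\item there are examples with $\dalb(C)\ge2$, $K_S^2$ arbitrarily large and $K_SC\ge K_S^2-5\sqrt{K_S^2}$;
\item for all integers $m\ge1$ and $r\ge0$ there is an example with $\dalb(C)=1$, $K_S^2=4m$, $g=2mr+1$ and $K_SC=4K_S^2+2g-2$.
\end{enumerate}
\end{thm}

Since $K_S^2\ge2q$, Theorem \ref{main} combines with \eqref{eq:mlp2} and \eqref{eq:mlp1} into a statement in which the defect no longer appears. (Rational curves have defect $q$, so they are covered by Theorem \ref{defective} (i).)

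\begin{cor}\label{cor}
On a minimal surface $S$ of general type with $q\ge2$, every irreducible curve $C$ of geometric genus $g\ge1$ satisfies
$$K_SC\le\Bigl(4+5000\,\frac{g-1}{q-1}\Bigr)K_S^2.$$
\end{cor}

For surfaces of maximal Albanese dimension a bound linear in $g$, with an unspecified constant depending on $S$, follows from work of Yamanoi \cite{yam2}. Miyaoka \cite{miy} gave explicit bounds for all curves when $K_S^2>c_2(S)$. That condition fails for many irregular surfaces, such as double covers of abelian surfaces branched on a smooth ample curve. Recently Guo, Hou and Xie \cite{ghx} announced the strong Green--Griffiths--Lang conjecture for all surfaces of general type; their work is not used here. What is new in Corollary \ref{cor}, to our knowledge, is the explicit and linear dependence on $K_S^2$, together with the gain of the factor $q-1$.

The proof of Theorem \ref{main} takes place on the product of $S$ with the normalization of $C$. The graph of $C$ is contracted by the difference map from this threefold to $A$. Hence it is Albanese defective on any surface through it, and one can argue as in \cite{lu} and \cite{mlp}, with an inequality of Miyaoka taking care of the degenerate cases. The difficulty is to find such a surface of small degree. For $q\ge3$ it is cut out by $2$-forms, in the spirit of the Bloch--Ochiai theorem \cite{ochiai}. For $q=2$ we obtain it by interpolation. The use of jets to control multiple intersections goes back to \cite{nwy}. The use of an auxiliary section with high contact along a locus of codimension two is due, in this context, to Yamanoi \cite{yam1}; compare also \cite{lewko}.

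Theorem \ref{defective} (iii) with $r=0$ shows that the number $4$ in Corollary \ref{cor} cannot be lowered. Sharpness was expected in \cite{lu}, whereas in \cite{mlp} the coefficient $4$ was thought to be too large. By Example \ref{ex:product}, the factor $(g-1)/(q-1)$ has the right order of magnitude. The constants $32$ and $5000$ have not been optimized. We do not know whether $K_SC$ is always bounded by an absolute multiple of $K_S^2+g$. Corollary \ref{cor} gives a bound of this form whenever $g/q$ or $K_S^2/q$ is bounded.

The examples that prove Theorem \ref{defective} (ii) and (iii) are in \S\ref{sec:ex}.

\medskip
\noindent{\bf Notation and conventions:} We work over $\mathbb C$. Numerical equivalence is denoted by $\equiv$. A {\em fibration} is a morphism with connected fibres onto a smooth curve. Pull-backs of bundles and divisors are often denoted by the same symbol. Throughout we write
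$$k:=K_S^2,\qquad e:=2g-2.$$

\section{Preliminaries}

In this section $S$ is minimal of general type with $q\ge2$. One has $k\ge2p_g\ge2q$ by \cite{debarre}. If $S$ has maximal Albanese dimension, then $k\ge4\chi(\OO_S)$ by \cite{pardini}. Noether's formula therefore gives
\begin{equation}\label{eq:c2}
c_2(S)\le5k,\qquad\text{and}\qquad c_2(S)\le 2k\ \text{ if }\dim a(S)=2.
\end{equation}
We also recall that canonical divisors are numerically connected: $D(K_S-D)\ge0$ if $D$ and $K_S-D$ are effective.

\begin{prop}[{\cite[Theorem 1.3 (i)]{miy}}]\label{miyaoka}
If $C\subset S$ is an irreducible curve of geometric genus $g$, then for every $\alpha\in[0,1]$
$$\alpha^2(C^2+3K_SC-3e)-2\alpha(2K_SC-3e)+2(3c_2(S)-k)\ge0.$$
\end{prop}

\begin{lem}\label{lem:nef}
Assume $g\ge1$. Let $H$ be a nef divisor with $K_SH>0$ and let $d\ge 2HC/K_SH$. Then
$$K_SC\le 3e+\tfrac12(d+3)(3c_2(S)-k).$$
In particular, this holds if $d\ge CG$, where $G$ is a fibre of a fibration of $S$.
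\end{lem}

\begin{proof}
We claim that $(K_SH)C^2\le2(K_SC)(HC)$. This is clear if $C^2\le0$. Otherwise write $K_S\equiv xC+K'$ and $H\equiv yC+H'$ with $K'C=H'C=0$. Then $-K'^2\le x^2C^2$ and $-H'^2\le y^2C^2$, so $K'H'\le xyC^2$ by the index theorem, and the claim follows.

Thus $C^2\le d\,K_SC$, and it suffices to take $\alpha=2/(d+3)$ in Proposition \ref{miyaoka}. For the last assertion, note that $K_SG\ge2$.
\end{proof}

Assume now that $\dalb(C)=0$, so that $g\ge q\ge2$. Let $\nu\colon N\to S$ be the normalization of $C$, let $X:=N\times S$ and let $\Delta\subset X$ be the graph of $\nu$. The map
$$\Phi\colon X\to A,\qquad \Phi(c,p)=a(p)-a(\nu(c)),$$
contracts $\Delta$ to $0$. Denote by $K$ the pull-back of $K_S$ to $X$ and by $F$ the class of $\{c\}\times S$. These classes are nef, and
$$K^3=0,\quad F^2\equiv0,\quad K^2F=k,\quad K_X\equiv K+eF,\quad K\Delta=K_SC.$$

\begin{prop}\label{surface}
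Assume that $\dim a(S)=2$. Let $W\subset X$ be an irreducible surface containing $\Delta$. Let $L\equiv nK+hF$, with $n,h\ge0$, be such that $L-W$ is numerically equivalent to an effective $\mathbb Q$-divisor. Then
$$K_SC\le KW(L+K_X)\qquad\text{or}\qquad K_SC\le3e+\tfrac52(h+3)k.$$
\end{prop}

\begin{proof}
If $W$ does not dominate $S$, then $W=N\times C$ and $K_SC=KWF$, so the first inequality holds. Assume that $W$ dominates $S$. The degree of $W\to S$ is $K^2W/k\le K^2L/k=h$. The map $W\to N\times A$ with second component $\Phi$ is generically finite onto its image, because $a$ is. In particular $Y:=\Phi(W)$ is not a point.

Let $W'\to W$ be a resolution and let $\Delta'\subset W'$ be an irreducible curve mapping onto $\Delta$. Suppose first that $Y$ is not an elliptic curve. Then some nonzero $2$-form on $W'$ vanishes along $\Delta'$. Indeed, if $Y$ is a surface we take the pull-back of a general $2$-form of $A$. If $Y$ is a curve of geometric genus $\ge2$, we take the wedge product of a $1$-form of $N$ with a $1$-form of the normalization of $Y$ that vanishes at the image of $\Delta'$. Since $K$ is nef and the conductor of $W$ is effective, adjunction gives
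$$K_SC\le K\Delta'\le KK_{W'}\le KW(W+K_X).$$
Write $L\equiv rW+D$ with $r\ge1$ and $D$ effective not containing $W$. Then $rKW^2\le KWL$ and $KWL\ge0$. So $KW^2\le KWL$, and the first inequality follows.

Suppose now that $Y$ is an elliptic curve. Then $S$ and $C$ have the same image in $A/Y$, which is therefore a curve. Let $f\colon S\to B$ be the fibration given by the Stein factorization, and let $G$ be a fibre. The image of $W$ in $B\times B$ under $(f\nu)\times f$ is an irreducible curve. It contains the diagonal, so it is the diagonal. Hence $W\subset N\times_BS$. Since $f$ is flat with irreducible general fibre, $W=N\times_BS$. So $CG=\deg(W\to S)\le h$, and the second inequality follows from Lemma \ref{lem:nef} and \eqref{eq:c2}.
\end{proof}

\section{The proof of Theorem \ref{main}}

We keep the notation of the previous section and set $\gamma:=(g-1)/(q-1)\ge1$. Note that $3e\le3\gamma k$, because $k\ge2q$.

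\begin{step}{\em Statement (i) holds if $a(S)$ is a curve, or if $q\ge3$ and $S$ has a fibration onto a curve of genus $b\ge q/2$.}\smallskip\\
Since $\dalb(C)=0$, the curve $C$ dominates the base of any fibration onto a curve of genus $b\ge2$. By the Hurwitz formula, it does so with degree $d\le(g-1)/(b-1)$. We apply Lemma \ref{lem:nef} and \eqref{eq:c2}.

If $a(S)$ is a curve, we can take $b=q$, and we get $K_SC\le3\gamma k+7(\gamma+3)k\le31\gamma k$. If $a(S)$ is a surface, we have $b-1\ge(q-1)/3$, and we get $K_SC\le 3\gamma k+\frac52(3\gamma+3)k\le18\gamma k$.
\end{step}

\begin{step}{\em Statement (i) holds in general.}\smallskip\\
We may assume that $q\ge3$ and $\dim a(S)=2$. Set $V:=H^0(\Omega^1_S)$ and $n:=\lfloor q/2\rfloor$, so that $q-n\ge2$ and $e/n\le4\gamma$. By Step 1 and the Castelnuovo--de Franchis theorem, we may also assume:
\begin{itemize}
\item[$(*)$] every subspace of $V$ of codimension $\le n$ contains two forms whose wedge product is nonzero.
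\end{itemize}

Let $M$ be the kernel of $V\otimes\OO_N\to\omega_N$. It is a subbundle of rank $q-1$ and degree $\ge-e$. It has no sections, since $\dalb(C)=0$. So its Harder--Narasimhan slopes, repeated according to rank, are numbers $0>\mu_1\ge\dots\ge\mu_{q-1}$ with sum $\ge-e$. It follows that $\mu_i>-e/(q-i)$ for $i\ge2$.

For $q-n\le i\le q-1$, let $M_i$ be the smallest term of rank $\ge i$ in the Harder--Narasimhan filtration. Define the ideal $\mathfrak b_i\subset\OO_X$ by letting $\mathfrak b_i(K)$ be the image of the wedge product map $\bigwedge^2M_i\to\OO_X(K)$. Two $1$-forms that annihilate the same tangent direction at a point are proportional there, so $\mathfrak b_i$ vanishes on $\Delta$. By $(*)$, $\mathfrak b_i\ne0$. Set
$$L_i:=K+\frac{2e}{q-i}F.$$
The minimal slope of ${\rm Sym}^m\bigwedge^2M_i$ is at least $2m\mu_i$, and a bundle on $N$ of minimal slope $>2g-1$ is globally generated. Hence $\mathfrak b_i^m(mL_i)$ is globally generated for $m$ large and divisible. Dividing the divisor of a general section by $m$, we obtain an effective $\mathbb Q$-divisor $D_i\equiv L_i$ with $\mult_\Delta D_i\ge1$.

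If $\mathfrak b_i$ does not vanish on a given irreducible surface $W$, then $D_i$ can be chosen to meet $W$ properly, and so
\begin{equation}\label{eq:bezout}
(\mult_\Delta W)\,K_SC\le KWL_i.
\end{equation}

Write $L:=L_{q-n}=K+hF$, where $h=2e/n\le8\gamma$. Suppose that $\mathfrak b_{q-n}$ vanishes on no surface through $\Delta$. Summing \eqref{eq:bezout} over the components of $D_{q-n}$ through $\Delta$, with their coefficients, gives $K_SC\le KL^2=2hk\le16\gamma k$.

So assume that $\mathfrak b_{q-n}$ vanishes on an irreducible surface $W\supset\Delta$. Then $W\le D_{q-n}$, hence $K^2W\le hk$ and $KWF\le k$. If $W=N\times C$, the last inequality reads $K_SC\le k$. So we may assume that $W$ dominates $S$.

Let $i$ be the largest index such that $\mathfrak b_i$ vanishes on $W$, and set $\rho:=q-i$ and $r:=\lfloor n/\rho\rfloor\ge1$. For general $c_1,\dots,c_r\in N$ the fibres $W_{c_j}\subset S$ are reduced curves without common components. The intersection of the subspaces $(M_i)_{c_j}\subset V$ has codimension at most $r\rho\le n$. By $(*)$, some canonical divisor of $S$ contains $\sum_jW_{c_j}$. Therefore
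$$KWF\le k/r.$$

If $\rho\ge2$, then $n\le\rho r+\rho-1\le3(\rho-1)r$, and \eqref{eq:bezout} for the index $i+1$ gives
$$K_SC\le hk+\frac{2ek}{(\rho-1)r}\le\frac{8ek}n\le32\gamma k.$$
If $\rho=1$, then $r=n$ and we apply Proposition \ref{surface}. Either
$$K_SC\le2hk+(h+e)k/n\le7ek/n\le28\gamma k,$$
or $K_SC\le3\gamma k+\frac52(8\gamma+3)k\le31\gamma k$. This proves (i).
\end{step}

For the rest of the proof $A$ is an abelian surface and $a$ is surjective. We have to show that $K_SC\le2500ek$. Let $R\in|K_S|$ be the ramification divisor of $a$, and let $B$ be the union of the $1$-dimensional components of $a(R)$.

\begin{step}\label{st:translate}{\em We may assume that $a(C)$ is not a translate of a component of $B$. In particular $C\not\subset R$.}\smallskip\\
The curve $C_0:=a(C)$ generates $A$, so it is ample and has geometric genus $\ge2$. Hence $\deg(C\to C_0)\le g-1$, and $H:=a^*C_0$ satisfies $HC\le(g-1)C_0^2$. If $C_0$ is a translate of a component of $B$, then $K_SH=RH\ge C_0^2$. Lemma \ref{lem:nef} then gives $K_SC\le3e+\frac52(e+3)k$, which is enough.
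\end{step}

For $c\in N$, let $m_c$ be the order of $\nu^*R$ at $c$ and let $b_c-1$ be the vanishing order of the differential of $a\nu$ at $c$. Thus $\sum m_c=K_SC$ and $\sum(b_c-1)\le e$. We say that $c$, and the corresponding point of $\Delta$, is {\em simple} if $m_c=b_c=1$. Fix general linear coordinates $x,y$ on the universal cover of $A$. The slope $s:=dy/dx$ is a nonconstant rational function on $N$ of degree $\le e$.

\begin{step}\label{st:simple}{\em There are at least $K_SC-44ek$ simple points.}\smallskip\\
Consider the map $j:=(s,ds/dx)\colon N\to\PP^1\times\PP^1$, whose components have degrees at most $e$ and $3e$. Define $j$ in the same way on the normalization of each component of $B$. Let $\mathcal B\subset\PP^1\times\PP^1$ be the union of the following curves:
\begin{itemize}
\item the images under $j$ of the components of $B$ of geometric genus $\ge2$;
\item the lines $\{s_0\}\times\PP^1$, where $s_0$ is the slope of an elliptic component of $B$;
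\item the lines $\{s_0\}\times\PP^1$ such that, at the general point of some curve contracted by $a$, the image of $da$ is the fixed line of slope $s_0$.
\end{itemize}
A curve of nonconstant slope is determined up to translation by its image under $j$, since this image gives $dx/ds$ and $dy/ds$ locally as functions of $s$. So $j(N)\not\subset\mathcal B$ by Step \ref{st:translate}, and we write $j^*\mathcal B=\sum i_c\,c$.

Let $\Gamma$ be a component of $R$ not contracted by $a$. Then $K_S\Gamma\ge1$ and $2p_a(\Gamma)-2\le2K_S\Gamma$. So the curve of $\mathcal B$ attached to $a(\Gamma)$ contributes at most $6e\cdot2K_S\Gamma$ to $\sum i_c$. The contracted curves have negative definite intersection matrix and are orthogonal to $a^*H^{1,1}(A)$. So their number is at most $h^{1,1}(S)-4=c_2(S)+2-2p_g\le2k$. Altogether $\sum i_c\le14ek$. Since $k\ge4$, it now suffices to prove that
\begin{equation}\label{eq:local}
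m_c\le3i_c+5(b_c-1)\qquad\text{if $c$ is not simple.}
\end{equation}

Fix a nonsimple point $c$ with $m:=m_c>0$, and put $b:=b_c$. Move the origin to $a\nu(c)$ and choose a parameter $t$ at $c$ with $a\nu(t)=(t^b,\phi(t))$. Near the origin, the points of $B$ with $x=t^b$ are given by finitely many Puiseux series $y=\beta(t)$, all different from $\phi$. Let $\kappa$ be the maximum of $\ord_t(\phi-\beta)$, with $\kappa:=b$ if there are none.

If $\kappa>2b$, then the first two derivatives with respect to $x$ of some $\phi-\beta$ are $O(|t|^{\kappa-2b})$. So the distance from $j(t)$ to $\mathcal B$ is $O(|t|^{\kappa-2b})$. In all cases, therefore,
\begin{equation}\label{eq:kappa}
\kappa\le i_c+2b.
\end{equation}

Next we claim that
\begin{equation}\label{eq:mean}
m<\kappa+b.
\end{equation}
For a fixed small $\epsilon>0$ and all small $t_0>0$, the map $(t,w)\mapsto(t^b,\phi(t)+w)$ embeds the bidisc $P=\{|t-t_0|<\epsilon t_0,\ |w|<\epsilon t_0^\kappa\}$ in $A\setminus a(R)$. Over this open set $a$ is a finite unramified covering. So the embedding lifts to an embedding $\ell\colon P\to S$ with $\ell(t,0)=\nu(t)$.

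Choose $l>0$ and $\omega\in H^0(lK_S)$ not vanishing at $\nu(c)$, and write $\ell^*\omega=f\,(dt\wedge dw)^l$. Then $|f(t_0,0)|^{1/l}$ is comparable to $t_0^{b-1-m}$. Since $|f|^{2/l}$ is plurisubharmonic,
$$\int_{\ell(P)}|\omega|^{2/l}\ \ge\ {\rm const}\cdot t_0^{2(1+\kappa)}\,t_0^{2(b-1-m)}={\rm const}\cdot t_0^{2(\kappa+b-m)},$$
with a positive constant independent of $t_0$. The left side tends to $0$ with $t_0$, because $\ell(P)$ lies in a shrinking neighbourhood of a fibre of $a$. This proves \eqref{eq:mean}.

By \eqref{eq:kappa} and \eqref{eq:mean} we have $m\le i_c+3b-1$. This gives \eqref{eq:local} if $b\ge2$. If $b=1$, then $m\ge2$, and it remains to show that $i_c\ge1$.

In this case there are local coordinates $(x,v)$ on $S$ such that $\nu(t)=(t,0)$ and $a=(x,y(x,v))$. An equation of $R$ is
$$\partial y/\partial v={\rm unit}\cdot x^r\prod(v-v_i(x)),$$
where the $v_i$ are Puiseux series of positive order. Suppose the product is not empty, and let $v_1$ have maximal order. Then $\partial y/\partial v=O(|x|^m)$ for $|v|\le|v_1(x)|$, so $y(x,v_1(x))-\phi(x)=o(|x|^m)$. Hence $\kappa>2$, and $i_c\ge1$ by \eqref{eq:kappa}.

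If the product is empty, then $r=m\ge2$ and $y-\phi(x)$ is divisible by $x^2$. So the curve $x=0$ is contracted by $a$, and the image of $da$ along it has slope $s(c)$. Again $i_c\ge1$.
\end{step}

The $2$-form $\Phi^*(dx\wedge dy)$ defines a section $\partial$ of $T_X\otimes K_X$. If $t$ and $(u,v)$ are local coordinates on $N$ and $S$, it is given by
$$(\partial f)\,dt\wedge du\wedge dv=df\wedge\Phi^*(dx\wedge dy).$$
The function $J:=\partial t$ is a local equation of $R$. The field $\partial$ vanishes exactly where $d\Phi$ has rank $\le1$. It is tangent to $\Delta$, on which it restricts to $J(\nu(t))\,d/dt$.

Hence at a simple point $\partial$ vanishes, its linear part has a nonzero eigenvalue along $\Delta$, and $d\Phi\ne0$. Take a component $w$ of $\Phi$ as a local coordinate. Up to a unit, $\partial$ is the Hamiltonian field of the other component on the level sets of $w$, so the Hessian of that component is nondegenerate. By the Morse lemma with parameters, there are coordinates $(w,u_1,u_2)$ in which
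\begin{equation}\label{eq:normal}
\Phi=(w,\ u_1u_2+\varphi(w)),\qquad \partial={\rm unit}\cdot\Bigl(u_1\frac{\partial}{\partial u_1}-u_2\frac{\partial}{\partial u_2}\Bigr).
\end{equation}
Let $Z$ be the union of the components of the zero set of $\partial$ that contain a simple point. By Step \ref{st:simple} we may assume $Z\neq\emptyset$. By \eqref{eq:normal}, $Z$ is a curve, smooth at the simple points, and $\Phi$ contracts none of its components.

\begin{step}\label{st:Z}{\em One has $KZ\le ek$ and $FZ\le2k$, hence $K_XZ\le3ek$. Moreover $K_X$ has positive degree on each component of $Z$.}\smallskip\\
At a simple point $d(a\nu)$, $da$ and $dJ$ are nonzero, so the same is true at the general point $(c,p)$ of any component of $Z$. At such a point $p\in R$, and the image of $da_p$ is the line of slope $s(c)$. Since $s$ is nonconstant, each component of $Z$ dominates a component of $R$. Moreover at most $\deg s\le e$ points of $Z$ lie over a general point of a component of $R$. Thus $KZ\le ek$.

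For general $c$, the $FZ$ points of $Z$ on $\{c\}\times S$ are isolated zeros of the form $\theta=a^*(dy-s(c)dx)$. The divisorial part $D$ of the zero scheme of $\theta$ is contained in $R$. Hence
$$FZ\le c_2(\Omega_S^1(-D))=c_2(S)-D(K_S-D)\le2k.$$

Finally, a curve on which $K_X$ has degree $0$ is a $(-2)$-curve in some $\{c\}\times S$, and is therefore contracted by $\Phi$.
\end{step}

Along $Z$ the linear part of $\partial$ is a map $\Lambda\colon T_X\to T_X\otimes K_X$, with eigenvalues $0$ and $\pm\lambda$. Let $\hat Z$ be the normalization of the double cover of $Z$ defined in the total space of $K_X$ by $\lambda^2=\frac12{\rm tr}\,\Lambda^2$. It may be disconnected. On it $\lambda$ is a section of $K_X$ that vanishes identically on no component. Let $T$ and $T'$ be the line subbundles of $T_X|_{\hat Z}$ that are generically the eigenlines of $\lambda$ and $-\lambda$.

\begin{step}\label{st:T}{\em One has $\deg T\ge-K_X\hat Z$, and $\deg T|_{Z'}\le2K_XZ'$ for each component $Z'$ of $\hat Z$.}\smallskip\\
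Let $\Pi$ be the rank $2$ subbundle generically spanned by $T$ and $T'$. By \eqref{eq:normal}, $\Pi$ is the kernel of $d\Phi$. So $T_X/\Pi$ injects into a trivial bundle, and $\deg\Pi\ge-K_X\hat Z$. The map $\Lambda+\lambda\colon\Pi/T'\to T\otimes K_X$ is nonzero on each component, so $\deg T+\deg T'\ge-2K_X\hat Z$. The covering involution of $\hat Z$ exchanges $T$ and $T'$, and the first inequality follows.

If the projection $T\to T_N$ is nonzero on $Z'$, then $\deg T|_{Z'}\le0$. Suppose that it is zero, and let $\Gamma$ be the component of $R$ dominated by $Z'$. From $\partial t=J$ we get $dJ=dt\circ\Lambda$, so $dJ(T)=0$. Thus $T$ is generically the tangent line of $\Gamma$. Since $d\Phi(T)=0$, the curve $\Gamma$ is contracted by $a$. Hence $\Gamma^2<0$, and $p_a(\Gamma)\le K_S\Gamma$ by adjunction.

On the normalization of $\Gamma$, the subbundle of $T_S$ given by the tangent lines has degree
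$$2-2g(\Gamma)+\sum(\mu-1)\le2+p_a(\Gamma)\le2+K_S\Gamma,$$
where $\mu$ runs over the multiplicities of the branches of $\Gamma$.

Since $\Phi$ does not contract $Z'$, this curve dominates $N$. So $s$ is a nonconstant function on $Z'$ of degree $\le eFZ'$. By the proof of Step \ref{st:Z}, it factors through the normalization of $\Gamma$. Hence $d:=\deg(Z'\to\Gamma)\le eFZ'$, and
$$\deg T|_{Z'}\le d(2+K_S\Gamma)\le2eFZ'+KZ'\le2K_XZ'.$$
\end{step}

Let $L\equiv16K+75eF$ be the external product of $\OO_S(16K_S)$ with a line bundle of degree $75e$ on $N$.

\begin{step}\label{st:section}{\em There is a nonzero $\sigma\in H^0(X,L)$ whose restriction to $\Delta$ vanishes to order $\ge17$ at every simple point.}\smallskip\\
We work near an arbitrary point of $\hat Z$, using coordinates on $X$ and trivializations of $K_X$ and $L$. For $z\in\hat Z$ let $\psi_0(z)$ be its image in $X$, and let $\psi_1(z)$ be a local generator of $T$. When $\lambda(z)\ne0$ we look for a formal arc $\psi=\sum\psi_i(z)\tau^i$ with
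$$\lambda\,\tau\,\frac{d\psi}{d\tau}=\partial(\psi).$$
For $i\ge2$ this equation expresses $(i\lambda-\Lambda)\psi_i$ as a sum of multilinear terms in $\psi_{i_1},\dots,\psi_{i_r}$, with coefficients holomorphic in $z$. Here $r\ge2$ and the indices are positive with sum $i$. Since $\det(i\lambda-\Lambda)=i(i^2-1)\lambda^3$, there is a unique solution. By induction $\lambda^{3(i-1)}\psi_i$ is holomorphic for all $i\ge1$, also at the zeros of $\lambda$.

A formal vector field in one variable with a simple zero is linearizable. So the image of $\psi$ is the only smooth formal curve through $\psi_0(z)$ that is invariant under $\partial$ and tangent to $T$. In particular it does not depend on our choices.

Let $V_i\subset H^0(X,L)$ be the space of sections that vanish to order $\ge i$ on all these formal curves. For $\sigma\in V_i$, the coefficient of $\tau^i$ in $\sigma(\psi)$ defines a meromorphic section of $L\otimes T^{-i}$ on $\hat Z$. For $i\ge1$ it becomes holomorphic after multiplication by $\lambda^{3(i-1)}$. Thus $V_i/V_{i+1}$ embeds in $H^0(\hat Z,\mathcal L_i)$, where
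$$\mathcal L_0:=L,\qquad \mathcal L_i:=L\otimes T^{-i}\otimes K_X^{3(i-1)}\quad(i\ge1).$$

Since $L-2K_X$ is nef, Step \ref{st:T} shows that $\mathcal L_i$ has nonnegative degree on each component of $\hat Z$. By Step \ref{st:Z} there are at most $K_X\hat Z$ components. Hence $h^0(\mathcal L_i)\le\deg\mathcal L_i+K_X\hat Z$. By Step \ref{st:T} again, this is at most $L\hat Z+(4i-2)K_X\hat Z$ for $i\ge1$. Step \ref{st:Z} gives $L\hat Z\le332ek$ and $K_X\hat Z\le6ek$, so
$$\dim V_0/V_{17}\le17L\hat Z+513K_X\hat Z\le8722ek.$$
On the other hand,
$$\dim V_0=\bigl(75e-\tfrac e2\bigr)\bigl(120k+\chi(\OO_S)\bigr)>8940ek.$$
So there is a nonzero $\sigma\in V_{17}$. At a simple point, the germ of $\Delta$ is the formal curve attached to one of the two points of $\hat Z$ above it. Hence $\sigma$ has the required property.
\end{step}

\begin{step}{\em Conclusion.}\smallskip\\
Suppose $\sigma|_\Delta\ne0$. Steps \ref{st:simple} and \ref{st:section} give
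$$17(K_SC-44ek)\le L\Delta=16K_SC+75e,$$
that is, $K_SC\le748ek+75e$.

Otherwise some component $W$ of the divisor of $\sigma$ contains $\Delta$. By Proposition \ref{surface}, either
$$K_SC\le KL(L+K_X)=(16\cdot76+75\cdot17)ek=2491ek,$$
or $K_SC\le3e+\frac52(75e+3)k$. In all cases $K_SC\le2500ek$, and Theorem \ref{main} is proved.
\end{step}

\section{The proof of Theorem \ref{defective} (i)}

Let $A_C$ be the quotient of $A$ by the abelian subvariety generated by $a(C)-a(C)$, and let $a_C\colon S\to A_C$ be the induced map, which contracts $C$. As in \cite{mlp}, we distinguish two cases.

If $a_C(S)$ is a curve, then $C$ lies in a fibre $G$ of a fibration onto a curve of genus $b\ge2$. Arakelov's inequality $k\ge4(b-1)K_SG$ (see \cite{beauville}) gives $K_SC\le k/4\le k-2\sqrt k+2$.

Assume that $a_C(S)$ is a surface. Write the divisor of the pull-back of a general $2$-form of $A_C$ as $U_0+\sum r_iR_i$, where $U_0\ge C$ is contracted by $a_C$ and the distinct irreducible curves $R_i$ are not. In particular no $R_i$ is rational. Put $k_i:=K_SR_i$ and $x:=\sum r_ik_i$. Then $K_SC\le k-x$, so it is enough to prove that $k\le(x+2)^2/4$.

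If $K_S\equiv U+D$, then
\begin{equation}\label{eq:UD}
k=U^2+2K_SD-D^2.
\end{equation}
If $p_a(R_i)=1$, then $R_i$ is smooth elliptic and $-R_i^2=k_i$. If $p_a(R_i)\ge2$, then $-R_i^2\le k_i-2\le k_i^2/8$.

Suppose no $R_i$ has arithmetic genus $1$. We take $U=U_0$ in \eqref{eq:UD}. As $U_0^2\le-1$, we get
$$k\le-1+2x+\frac{x^2}8=\frac{(x+2)^2}4-\frac{(x-4)^2}8.$$

Otherwise let $R_1$ have the largest multiplicity, say $r$, among the $R_i$ of arithmetic genus $1$, and take $U=U_0+rR_1$. This divisor is contracted by the nonconstant map from $S$ to the quotient of $A_C$ by an elliptic curve, so $U^2\le0$. Let $y$ be the sum of the $r_ik_i$ over the other components of arithmetic genus $1$, and let $z$ be the sum over those of arithmetic genus $\ge2$. Then $x\ge r+y+z$, and \eqref{eq:UD} gives $k\le(r+2)y+2z+z^2/8$. Therefore
$$\frac{(x+2)^2}4-k\ \ge\ \frac{(r+2-y)^2}4+\frac{(r+y-2)z}2+\frac{z^2}8.$$
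The right side is nonnegative if $r+y\ge2$. In the remaining case $r=1$, $y=0$ it equals $9/4-z/2+z^2/8>0$. \qed

\section{Examples}\label{sec:ex}

The first two examples prove parts (iii) and (ii) of Theorem \ref{defective}. The third concerns the order of growth in Theorem \ref{main}.

\begin{ex}[Curves with $\dalb(C)=1$ and $K_SC=4K_S^2+2g-2$]
Let $E$ be an elliptic curve and let $d:=r+4$. Choose two standard generating loops of $\pi_1(E\setminus\{0\})$ that meet only at the base point. Send them to the permutations $(1\,2\,\dots\,d-1)$ and $(1\,2\,d)$. These generate a transitive group, and their commutator is a product of two disjoint transpositions. We obtain a cover $D\to E$ of degree $d$ with exactly two ramification points, both simple and both over $0$. So $D$ has genus $2$.

The two permutations fix the letters $d$ and $3$ respectively. Hence the two loops lift to disjoint closed loops, with classes $u,v\in H_1(D,\mathbb Z)$. In particular the kernel $E'$ of the map from the Jacobian $J(D)$ to $E$ is connected. If $u',v'$ is a basis of $H_1(E',\mathbb Z)$, then $u,v,u',v'$ is a basis of $H_1(D,\mathbb Z)$. Embed $D$ in $J(D)$ using a point over $0$. Then $D$ is simply tangent to $E'$ at two points and meets it transversally at $r$ further points.

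Let $A\to J(D)$ be the isogeny of degree $4m$ given by the sublattice $\langle u,v,2u',2mv'\rangle$. Let $B$ and $\Gamma$ be the preimages of $D$ and $E'$. The curve $\Gamma$ is connected, because the sublattice maps onto $H_1(E,\mathbb Z)$. The intersection form takes even values on the sublattice, so $B\in|2L|$ for some line bundle $L$. The corresponding double cover $S\to A$ branched on $B$ is smooth, $K_S$ is ample, $q=2$ and $K_S^2=B^2/2=4m$.

Let $C$ be the preimage of $\Gamma$ in $S$. Its normalization is a double cover of $\Gamma$ with $4mr$ branch points, so $C$ is irreducible if $r>0$. If $r=0$ and this cover splits, we tensor $L$ with a $2$-torsion line bundle that is nontrivial on $\Gamma$, which makes $C$ irreducible. Then $g=2mr+1$, $\dalb(C)=1$ and
$$K_SC=B\Gamma=4m(r+4)=4K_S^2+2g-2.$$
\end{ex}

\begin{ex}[Curves with $\dalb(C)\ge2$ and $K_SC$ close to $K_S^2$]
We start from Hirzebruch's ball quotient (\cite{hirz}; see also \cite{dcs}). It consists of the blow-up $\hat A$ of a certain abelian surface at one point, with exceptional curve $E$, and four disjoint elliptic curves $B_i\subset\hat A$ with $B_i^2=-1$ and $B_iE=1$. The pair $(\hat A,B)$, where $B=\sum B_i$, is the toroidal compactification of the quotient of the ball by a torsion free lattice $G\subset{\rm PU}(2,1)$.

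Choose loops $\tau_i\in G$ that lie in $E\setminus B$ and go around the points $E\cap B_i$. Each $\tau_i$ is represented by a unitary transvection along an isotropic vector $e_i$, which corresponds to the $i$-th cusp. Complete $e_1,e_2$ to a basis by a vector orthogonal to both. In this basis $\tau_1=I+\alpha E_{12}$ and $\tau_2=I+\beta E_{21}$, with $\alpha\beta\ne0$. Since $G$ is Zariski dense in ${\rm PGL}_3(\mathbb C)$, some $\eta\in G$ has no zero entry.

The preimage of $G$ in ${\rm SL}_3(\mathbb C)$ is defined over a finitely generated subring of $\mathbb C$. We may assume that the nonzero entries of $\eta$ and of the $\tau_i-I$ are units of this ring. Such a ring maps onto $\mathbb F_p$ for infinitely many primes $p\ge5$. For these $p$, the group $G$ acts on $\PP^2(\mathbb F_p)$. The elements $\tau_1,\tau_2$ generate ${\rm SL}_2(\mathbb F_p)$, whose orbits have $1$, $p+1$ and $p^2-1$ points. Because of $\eta$, the action of $G$ is transitive. Each $\tau_i$ has $p$ cycles of length $p$ and fixes the remaining points.

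Let $\pi\colon S'\to\hat A$ be the corresponding cover of degree $p^2+p+1$ branched on $B$. It is smooth, since $B$ is. Let $R$ be its reduced ramification divisor. Then $R\to B$ has degree $p$, so $R^2=-4$ and $R\,\pi^*E=4p$. From $K_{S'}=\pi^*E+(p-1)R$ we get $K_{S'}^2=3p^2-p-5$.

The smooth curve $\pi^{-1}(E)$ has a component $C$ of degree at least $p^2-1$ over $E$. For each $i$, at most one $p$-cycle of $\tau_i$ lies outside the corresponding orbit. Hence $RC\ge4(p-1)$ and
$$K_{S'}C\ge4(p-1)^2-(p^2+p+1)=3p^2-9p+3.$$

Every rational curve of $S'$ is a component of $\pi^{-1}(E)$. These components are disjoint, each has self-intersection equal to minus its degree over $E$, and at most one has degree $1$. Contracting that one, if it exists, gives a minimal surface $S$ of general type with
$$K_S^2-K_SC\le8p-7\le5\sqrt{K_S^2}.$$
The curve $C$ is contracted by a map from $S$ onto an abelian surface, so $\dalb(C)\ge2$.
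\end{ex}

\begin{ex}[Curves of large genus in a product]\label{ex:product}
Let $q\ge4$ and let $S$ be the product of two curves of genera $2$ and $q-2$, so that $k=8(q-3)$. Following \cite{cr}, embed $S$ by $|3K_S|$, project it generically onto $\PP^2$, and let $C$ be the preimage of a general rational curve of degree $n$. The curve $C$ is irreducible and ample, so $\dalb(C)=0$. We have $K_SC=3nk$, and the Hurwitz formula gives $2g-2=(30n-18)k$. Hence for every $n\ge1$
$$K_SC>\frac{g-1}5>\frac1{40}\cdot\frac{g-1}{q-1}\,K_S^2.$$
\end{ex}

\begin{thebibliography}{99}

\bibitem{beauville} A. Beauville, {\em L'in\'egalit\'e $p_g\ge2q-4$ pour les surfaces de type g\'en\'eral}, appendix to \cite{debarre}.

\bibitem{cr} C. Ciliberto, X. Roulleau, {\em On finiteness of curves with high canonical degree on a surface}, arXiv:1406.7478.

\bibitem{debarre} O. Debarre, {\em In\'egalit\'es num\'eriques pour les surfaces de type g\'en\'eral}, Bull. Soc. Math. France {\bf 110} (1982).

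\bibitem{dcs} L. F. Di Cerbo, M. Stover, {\em Classification and arithmeticity of toroidal compactifications with $3\overline c_2=\overline c_1^2=3$}, arXiv:1505.01414.

\bibitem{ghx} Guo, Hou, Xie, {\em Entire curves on surfaces of general type}, arXiv:2612.24584.

\bibitem{hirz} F. Hirzebruch, {\em Chern numbers of algebraic surfaces: an example}, Math. Ann. {\bf 266} (1984).

\bibitem{lewko} M. Lewko, {\em A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{lu} S. S. Y. Lu, {\em On surfaces of general type with maximal Albanese dimension}, arXiv:0808.1376.

\bibitem{mlp} M. Mendes Lopes, R. Pardini, {\em A uniform bound on the canonical degree of Albanese defective curves on surfaces}, arXiv:1103.4292.

\bibitem{miy} Y. Miyaoka, {\em The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem}, Publ. Res. Inst. Math. Sci. {\bf 44} (2008).

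\bibitem{nwy} J. Noguchi, J. Winkelmann, K. Yamanoi, {\em The second main theorem for holomorphic curves into semi-abelian varieties}, Acta Math. {\bf 188} (2002).

\bibitem{ochiai} T. Ochiai, {\em On holomorphic curves in algebraic varieties with ample irregularity}, Invent. Math. {\bf 43} (1977).

\bibitem{pardini} R. Pardini, {\em The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. {\bf 159} (2005).

\bibitem{yam1} K. Yamanoi, {\em Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. {\bf 16} (2004).

\bibitem{yam2} K. Yamanoi, {\em Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. {\bf 26} (2015).

\end{thebibliography}

\end{document}
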